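\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Conjecture}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\title{The Merino--Welsh conjecture for planar graphs and for simple graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 05C31; Secondary 05B35, 05C10}
\keywords{Tutte polynomial, Merino--Welsh conjecture, planar graph, random forest}

\begin{document}

\begin{abstract}
Merino and Welsh conjectured in 1999 that $\max\{T_G(2,0),T_G(0,2)\}\ge T_G(1,1)$ for every loopless and bridgeless graph $G$. Beke, Cs\'aji, Csikv\'ari, and Pituk [\emph{Adv. Math.} \textbf{446} (2024), 109674] showed that this fails for matroids. We prove the conjecture for all simple graphs. For planar graphs, with multiple edges allowed, we prove the stronger inequality $T_G(2,0)T_G(0,2)\ge T_G(1,1)^2$ conjectured by Conde and Merino. Both proofs pass from orientations to spanning trees through weighted spanning forests.
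\end{abstract}

\maketitle

\section{Introduction}

For a finite matroid $M$ on a set $E$ with rank function $r$, we are concerned with three values of the Tutte polynomial
\[
T_M(x,y)=\sum_{X\subseteq E}(x-1)^{r(E)-r(X)}(y-1)^{|X|-r(X)},
\]
namely $\tau(M)=T_M(1,1)$, $\alpha(M)=T_M(2,0)$, and $\alpha^*(M)=T_M(0,2)=\alpha(M^*)$. For the cycle matroid of a connected graph $G$, they count the spanning trees, the acyclic orientations, and the totally cyclic orientations of $G$. Graphs may have multiple edges unless they are called simple. For undefined matroid terms, see \cite{Oxley2011}.

Merino and Welsh \cite{MW} proposed the first inequality below, and Conde and Merino \cite{CM} proposed the second, which implies the first.

\begin{conjecture}
Every loopless and bridgeless graph $G$ satisfies
\begin{align}
\max\{\alpha(G),\alpha^*(G)\}&\ge\tau(G),\label{eq:max}\\
\alpha(G)\alpha^*(G)&\ge\tau(G)^2.\label{eq:product}
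\end{align}
\end{conjecture}

Jackson \cite{Jackson} proved that $T_M(c,0)T_M(0,c)\ge T_M(1,1)^2$ holds with $c=3$ for all matroids without loops and coloops. Beke, Cs\'aji, Csikv\'ari, and Pituk \cite{BCCP} showed that this requires $c\ge x_0\approx2.22668$, so that neither \eqref{eq:max} nor \eqref{eq:product} extends to matroids. Csikv\'ari \cite{Csikvari} reached $c=2.35$. The optimal value $c=x_0$ was obtained by Liu (see \cite{CX}), and Chen and Xie \cite{CX} gave a short proof by induction. For graphs, Thomassen \cite{Thomassen} proved \eqref{eq:max} for graphs of maximum degree three and for planar triangulations. Noble and Royle \cite{NR} proved \eqref{eq:product} for series--parallel graphs, and Xu, Dong, and Xu \cite{XDX} proved it for simple chordal graphs. For connected graphs with $n$ vertices and $m$ edges, V\'ali \cite{Vali} recently proved \eqref{eq:max} when $m/(n-1)$ lies outside $(1.64,2.55)$, and \eqref{eq:product} when it lies outside $(1.21,5.62)$.

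We prove \eqref{eq:product} for all planar graphs (Theorem~\ref{thm:planar}) and \eqref{eq:max} for all simple graphs (Theorem~\ref{thm:simple}). We do not settle \eqref{eq:max} for nonplanar graphs with multiple edges, nor \eqref{eq:product} for nonplanar graphs.

The proofs begin with series and parallel reductions of the kind used in \cite{CX,Jackson,NR}. These leave graphs built from doubled and subdivided edges, a shape shared by the matroid counterexamples. We then bound the number of acyclic orientations from below by a weighted count of forests (Lemma~\ref{lem:comparison}), and bound that count by a weighted count of spanning trees (Lemma~\ref{lem:trees}). The second bound rests on an analogue, for random forests, of Foster's theorem on effective resistances. It is the step that distinguishes graphs from general matroids. The remaining work consists of a short list of numerical inequalities, which can be checked on a calculator.

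\section{Some lemmas}

A \emph{triangle} is a three-element circuit and a \emph{triad} is a three-element cocircuit. We often use orthogonality: a circuit and a cocircuit never share exactly one element.

Given $a\in[0,1]^E$, let $X$ contain each element $e$ independently with probability $a_e$, and put
\[
A(M;a)=\EE\,(-1)^{|X|-r(X)},\qquad F(M;a)=\PP(X\text{ is independent}).
\]
Then $\alpha(M)=2^{|E|}A(M;\frac12)$, and $F$ is nonincreasing in each $a_e$. If $e$ is not a loop, then
\begin{equation}\label{eq:recursion}
A(M;a)=(1-a_e)A(M\backslash e;a)+a_eA(M/e;a),
\end{equation}
and likewise for $F$. Two elements in series, with probabilities $a,a'$, can be merged into one with probability $aa'$ without changing $A$ or $F$. Merging two parallel elements produces
\begin{equation}\label{eq:parallel}
\begin{aligned}
&\text{for $A$: the factor }1-2aa'\text{ and the probability }\frac{a+a'-3aa'}{1-2aa'};\\
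&\text{for $F$: the factor }1-aa'\text{ and the probability }\frac{a+a'-2aa'}{1-aa'}.
\end{aligned}
\end{equation}
These rules follow by conditioning on the two elements.

Part (i) of the first lemma is the case $c=2$ of \cite[Lemma~2.1]{CX}.

\begin{lemma}\label{lem:triangles}
Let $e$ be an element of a loopless matroid $M$. Then $\alpha(M)\ge m\,\alpha(M/e)$ holds
\begin{enumerate}
\item[(i)] with $m=2$;
\item[(ii)] with $m=3$, if $e$ lies in a triangle;
\item[(iii)] with $m=4$, respectively $m=9/2$, if $M=M(G)$ and the ends of $e$ have at least two, respectively three, common neighbours.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\alpha$ is nonnegative, vanishes in the presence of a loop, and satisfies $\alpha(M)=\alpha(M\backslash h)+\alpha(M/h)$ for every nonloop $h$. Put $\delta(M)=\alpha(M)-\alpha(M\backslash e)$. This equals $\alpha(M/e)$ if $M$ is loopless, and it is at most $0$ otherwise.

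We prove $\alpha(M)\ge m\delta(M)$ with loops allowed, assuming in (ii) only that $e$ is spanned by two other elements $f,g$. Both sides obey the same recursion in every further element, so we may take $E=\{e\}$ in (i) and $E=\{e,f,g\}$ in (ii). If there is a loop, or an element parallel to $e$, then $\delta\le0$. The remaining matroids $U_{1,1}$ and $U_{2,3}$ give equality.

For (iii), let $e=uv$, and let $z_1,\dots,z_t$ be common neighbours, where $t\in\{2,3\}$. We prove
\[
\alpha(G)-m\delta(G)\ge\frac13\sum_{i<j}\bigl(\alpha(G+z_iz_j)-\alpha(G)\bigr),
\]
allowing the named vertices to coincide. This suffices, because the right side is nonnegative when the $z_i$ are distinct. By the recursion, we may assume that the only edges are $e$ and the $2t$ edges $uz_i,vz_i$. If one of them is a loop, the inequality is clear. Otherwise, suppose that exactly $k$ of the $z_i$ are distinct. Then $\alpha(G)=2\cdot3^k$ and $\delta(G)=2^k$, while $\alpha(G+z_iz_j)$ is $0$ if $z_i=z_j$ and $\frac43\alpha(G)$ otherwise. For $t=2$, the inequality reads $-2\ge-2$ and $2\ge2$. For $t=3$, it reads $-3\ge-6$, $0\ge-2$, and $18\ge18$.
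\end{proof}

\begin{lemma}\label{lem:comparison}
Let $\gamma=14/11$. If $M$ is a simple matroid that is graphic or cographic, and $a\in[\frac14,\frac12]^E$, then
\[
A(M;a)\ge F(M;\gamma a).
\]
\end{lemma}

\begin{proof}
We use induction on $|E|$, the empty case being trivial. For an element $e$, let $\{e,f_i,g_i\}$ be the triangles through $e$. As $M$ is simple and binary, the pairs $\{f_i,g_i\}$ are disjoint, and they are the nontrivial parallel classes of $M/e$. We first choose $e$ so that
\begin{equation}\label{eq:choice}
\text{each circuit through $e$ contains at most two elements of }\textstyle\bigcup_i\{f_i,g_i\}.
\end{equation}
In a graphic matroid every $e$ will do, since the edges $f_i,g_i$ all meet $e$.

In the cographic case, write $M=M^*(G)$ with $G$ $3$-edge-connected. A circuit containing $e,f_i,g_i$ equals that triangle, so it suffices to find an edge lying in at most two $3$-edge cuts. If no side of such a cut has two or more vertices, any edge will do. Otherwise, let $U$ be a minimal such side. Some edge $e$ joins two distinct vertices of $U$, as otherwise at least six edges would leave $U$. Let $V$ be a side of a $3$-edge cut containing $e$. If $U$ and $V$ crossed, submodularity would show that exactly three edges leave each of $U\cap V$ and $U-V$, so an even number would leave $U$. Hence $V$ or its complement is a proper subset of $U$, and by minimality it consists of one end of $e$. This gives \eqref{eq:choice}.

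Let $a_i,a_i'$ be the probabilities of $f_i,g_i$, and set
\[
\omega_i=\frac{46}{33}\cdot\frac{a_ia_i'}{1-\gamma^2a_ia_i'},\qquad \Omega=\sum_i\omega_i,\qquad
F_d=F(M\backslash e;\gamma a),\qquad F_c=F(M/e;\gamma a).
\]
We claim that
\begin{equation}\label{eq:two-bounds}
A(M/e;a)\ge\bigl(1-(\gamma-1)\Omega\bigr)F_c
\qquad\text{and}\qquad F_d-F_c\ge\Omega F_c.
\end{equation}

For the first bound, merge the pairs $\{f_i,g_i\}$ by \eqref{eq:parallel}. Let $\bar a_i$ and $\bar b_i$ be the new probabilities in $A(M/e;a)$ and $F(M/e;\gamma a)$, respectively. Since $1-2\bar a_i=(1-2a_i)(1-2a_i')/(1-2a_ia_i')$, we have $\bar a_i\in[\frac14,\frac12]$. Moreover, $\bar b_i-\gamma\bar a_i$ has the sign of
\[
3-2\gamma-(2-\gamma^2)(a_i+a_i')+\gamma(4-3\gamma)a_ia_i'\ge\tfrac{9}{121}.
\]
The induction hypothesis for the simplification of $M/e$ and the monotonicity of $F$ therefore give
\[
A(M/e;a)\ge F_c\prod_i\frac{1-2a_ia_i'}{1-\gamma^2a_ia_i'}
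=F_c\prod_i\bigl(1-(\gamma-1)\omega_i\bigr)\ge\bigl(1-(\gamma-1)\Omega\bigr)F_c.
\]

For the second bound, give each element $h$ the weight $\gamma a_h/(1-\gamma a_h)$, and each set the product of the weights of its elements. Write $w_i,w_i'$ for the weights of $f_i,g_i$. Then
\begin{equation}\label{eq:omega}
\omega_i\le\min\left\{\frac{w_i}2,\ \frac{w_i'}2,\ \frac{w_iw_i'}{1+w_i+w_i'}\right\}.
\end{equation}
Indeed, the last term equals $\gamma^2a_ia_i'/(1-\gamma^2a_ia_i')$, and $\gamma^2>46/33$. For the first term it is enough to take $a_i'=\frac12$. The inequality then becomes $23(1-\gamma a_i)\le21(1-\gamma^2a_i/2)$, which holds for $a_i\ge\frac14$. The second term is symmetric.

Let $Z_1$ and $Z_0$ be the total weights of the independent subsets of $E-e$ that do and do not span $e$, so that $F_d/F_c=1+Z_1/Z_0$. Write $Z_0=X_i+Y_i+N_i$ according to whether the set spans $f_i$, spans $g_i$, or spans neither. If a set $I$ is counted by $N_i$, then $I\cup f_i$ does not span $e$, because $M$ is binary. Thus $X_i\ge w_iN_i$, and similarly $Y_i\ge w_i'N_i$. By \eqref{eq:omega},
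\[
w_i'X_i+w_iY_i=w_i'(X_i-w_iN_i)+w_i(Y_i-w_i'N_i)+2w_iw_i'N_i\ge2\omega_iZ_0.
\]
If $I$ is counted by $X_i$, then $I\cup g_i$ is counted by $Z_1$, and the circuit that it forms with $e$ contains $g_i$. The same holds for $Y_i$ and $f_i$. By \eqref{eq:choice}, each set arises in this way at most twice. Hence $2Z_1\ge\sum_i(w_i'X_i+w_iY_i)\ge2\Omega Z_0$, which proves \eqref{eq:two-bounds}.

Finally, \eqref{eq:recursion}, \eqref{eq:two-bounds}, and the induction hypothesis for $M\backslash e$ give
\[
A(M;a)\ge(1-a_e)F_d+a_e\bigl(F_c-(\gamma-1)(F_d-F_c)\bigr)
=(1-\gamma a_e)F_d+\gamma a_eF_c=F(M;\gamma a).\qedhere
\]
\end{proof}

For a loopless graph with positive edge weights $w$, let $Z(w)=\sum_I w^I$, where $I$ runs over the spanning forests and $w^I=\prod_{e\in I}w_e$. The \emph{random forest} takes the value $I$ with probability $w^I/Z(w)$. We write $P_{uv}$ and $P_{uvo}$ for the probabilities that the indicated vertices lie in one of its components.

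Gladkov \cite{Gladkov} proved an inequality of the following shape, with a constant factor, for percolation. Our proof uses a form of the determinantal description of forests in \cite{CJSSS}, together with the method of Lieb and Sokal \cite{LS}. Real stability was also applied to random forests in \cite{LL}.

\begin{lemma}\label{lem:three-point}
For all vertices $u,v,o$, we have $P_{uvo}^2\le P_{uv}P_{uo}P_{vo}$.
\end{lemma}

\begin{proof}
We may assume that the three vertices are distinct. A real polynomial is \emph{stable} if it does not vanish when all its variables lie in the open upper half-plane. Partial derivatives and real specializations of a stable polynomial are stable or zero, and a stable polynomial $c_0+c_1x+c_2y+c_3xy$ satisfies $c_1c_2\ge c_0c_3$; see \cite{Wagner}.

If $f$ is stable and multiaffine and $w>0$, then $f-w\,\partial_i\partial_jf$ is stable. Indeed, unless $\partial_i\partial_jf=0$, both $f/\partial_if$ and $\partial_if/\partial_i\partial_jf$ lie in the open upper half-plane whenever the variables do, so their product is not $w$.

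Let $L$ be the weighted Laplacian. The polynomial $\det(L+\operatorname{diag}(y))$ is stable, since $L$ is real and symmetric. By the matrix-tree theorem it equals $\sum_Iw^I\prod_Cy(C)$, where $C$ runs over the components of $I$ and $y(C)=\sum_{i\in V(C)}y_i$. Apply $\prod_{e=ij}(1-w_e\partial_i\partial_j)$ to it. The derivatives belonging to a set $R$ of edges annihilate the term of $I$, unless the $2|R|$ ends of these edges lie in distinct components of $I$. The surviving terms thus correspond to forests $I\cup R$ with at most one marked edge in each component. The result is the stable polynomial
\[
\sum_Iw^I\prod_C\bigl(y(C)-|E(C)|\bigr).
\]
Substituting $y_i=1+x_i$ shows that $\EE\prod_C(1+x(C))$ is stable. Set $x_o=x\in\mathbb R$, and set all other variables except $x_u,x_v$ to zero. We obtain $c_0+c_1x_u+c_2x_v+c_3x_ux_v$, where
\begin{gather*}
c_0=1+x,\qquad c_1=c_0-P_{uo}x,\qquad c_2=c_0-P_{vo}x,\\
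c_3=(1-P_{uv})c_0-(P_{uo}+P_{vo}-2P_{uvo})x.
\end{gather*}
Therefore
\[
c_1c_2-c_0c_3=P_{uv}(1+x)^2-2P_{uvo}\,x(1+x)+P_{uo}P_{vo}\,x^2\ge0
\]
for all real $x$. This quadratic form in $(1+x,x)$ is thus positive semidefinite, and the lemma follows.
\end{proof}

For $w>0$ and $0\le q\le2w/(1+2w)$, define
\[
z=z(q,w)=\frac{q^2}{4w(1-q)},\qquad \Pi(q,w)=1-\frac{1-q}{1-z}.
\]
Here $z\le q/2$. Each term of the series $(1-q)\sum_{j\ge0}z^j$ is convex in $q$, so $\Pi$ is concave in $q$. Its derivative in $q$ is
\[
\Pi'(q,w)=\frac1{(1-z)^2}\left(1-\frac{q}{2w(1-q)}\right),
\]
which is positive for $q<2w/(1+2w)$.

\begin{lemma}\label{lem:foster}
For the random forest $I$ of a connected loopless graph with $n$ vertices, there are numbers $q_e\in[0,2w_e/(1+2w_e)]$ such that
\[
\PP(e\in I)=\Pi(q_e,w_e)\qquad\text{and}\qquad\sum_eq_e\le n-1.
\]
\end{lemma}

\begin{proof}
Fix a vertex $o$. For an edge $e$ at $u$, let $x_{u,e}$ be the probability that the path in $I$ from $u$ to $o$ starts with $e$, given that this path exists. Then $\sum_{e}x_{u,e}=1$ for $u\ne o$, and $x_{o,e}=0$.

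Fix $e=uv$, put $w=w_e$, and let the symbols $P$ refer to the graph with $e$ deleted. Put $\eta=\sqrt{P_{uv}}$, and define $q_e$ by $q_e/(1-q_e)=2w(1-\eta)$. Then
\[
\frac1{\PP(e\notin I)}=1+w(1-\eta^2)=\frac{1-z(q_e,w)}{1-q_e},
\]
which is the first assertion. Next, put $\Delta=w(P_{uo}+P_{vo}-2P_{uvo})$. Lemma~\ref{lem:three-point} gives $2P_{uvo}\le\eta(P_{uo}+P_{vo})$, so $\Delta\ge w(1-\eta)(P_{uo}+P_{vo})$. Separating the forests that contain $e$ from the others, we find
\[
x_{u,e}=\frac{w(P_{vo}-P_{uvo})}{P_{uo}+\Delta},\qquad
x_{v,e}=\frac{w(P_{uo}-P_{uvo})}{P_{vo}+\Delta}.
\]
The numerators add up to $\Delta$, and the larger numerator has the smaller denominator. Hence
\[
x_{u,e}+x_{v,e}\ge\frac\Delta2\left(\frac1{P_{uo}+\Delta}+\frac1{P_{vo}+\Delta}\right)
\ge\frac{2\Delta}{P_{uo}+P_{vo}+2\Delta}\ge q_e.
\]
Summing over the edges completes the proof.
\end{proof}

For a matroid $K$ and vectors $\mu,\nu$ indexed by its elements, write
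\[
\Sigma_K(\mu,\nu)=\sum_{B\text{ a basis of }K}\ \prod_{e\in B}\mu_e\prod_{e\notin B}\nu_e,
\]
so that $\Sigma_{K^*}(\mu,\nu)=\Sigma_K(\nu,\mu)$. Operations on vectors are taken coordinatewise. For $0<a<1$ and $0<p\le2a/(1+a)$, put $z=z(p,a/(1-a))$ and $h=z/(1-z)$, and define
\begin{equation}\label{eq:munu}
\mu(a,p)=a\exp\frac{h(1-p)(2-p)}p,\qquad \nu(a,p)=(1-a)(1+h)\exp\bigl(-h(2-p)\bigr).
\end{equation}

\begin{lemma}\label{lem:trees}
Let $K$ be a loopless graphic matroid. If $0<a_e<1$ and $0<p_e\le2a_e/(1+a_e)$ for all $e$, then
\[
F(K;a)\ge\Sigma_K\bigl(\mu(a,p),\nu(a,p)\bigr).
\]
\end{lemma}

\begin{proof}
Represent $K$ by a connected graph with $n$ vertices, and put $w_e=a_e/(1-a_e)$. By continuity, we may assume that $p_e<2a_e/(1+a_e)=2w_e/(1+2w_e)$. Let
\[
\Lambda(p,w)=p\log w-(1-p)\log(1-z),\qquad
\Lambda'=\frac{\partial\Lambda}{\partial p}=\log w+\log(1-z)+\frac{h(2-p)}p,
\]
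where $z=z(p,w)$ and $h=z/(1-z)$. Then $w\,\partial_w\Lambda=\Pi$, and so $w\,\partial_w\Lambda'=\Pi'$. As $w\to\infty$, we have $\Lambda=p\log w+o(1)$ and $\Lambda'=\log w+o(1)$.

Put $c_e=\exp\Lambda'(p_e,w_e)$. Since $\Pi'(p_e,w)>0$ for $w\ge w_e$, the equation $\Lambda'(p_e,w_e(s))=\log c_e+s$ defines a smooth increasing function of $s\ge0$, with $w_e(0)=w_e$ and $\frac{d}{ds}\log w_e(s)=1/\Pi'(p_e,w_e(s))$. Consider
\[
J(s)=\log Z(w(s))-(n-1)s-\sum_e\bigl(\Lambda(p_e,w_e(s))-p_es\bigr).
\]
Let $q_e$ be given by Lemma~\ref{lem:foster} for the weights $w(s)$. Since $\partial\log Z/\partial\log w_e=\PP(e\in I)$, the concavity of $\Pi$ yields
\[
\frac{dJ}{ds}=\sum_e\left(p_e+\frac{\Pi(q_e,w_e(s))-\Pi(p_e,w_e(s))}{\Pi'(p_e,w_e(s))}\right)-(n-1)\le\sum_eq_e-(n-1)\le0.
\]
As $s\to\infty$, we have $w_e(s)\sim c_e\exp(s)$, so the spanning trees dominate $Z(w(s))$. Thus
\[
J(0)\ge\lim_{s\to\infty}J(s)=\log\Sigma_K(c,1)-\sum_ep_e\log c_e.
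\]
That is, $Z(w)\ge\Sigma_K(\kappa c,\kappa)$, where $\log\kappa_e=\Lambda(p_e,w_e)-p_e\Lambda'(p_e,w_e)$. Now multiply by $\prod_e(1-a_e)$, and note that $(1-a)\kappa c=\mu(a,p)$ and $(1-a)\kappa=\nu(a,p)$.
\end{proof}

The next lemma will be used when $K^*$ is not known to be graphic.

\begin{lemma}\label{lem:harris}
Let $K$ be a loopless graphic matroid with positive weights $w$, and let $0<\lambda<1$. Suppose that $\Pi(q,w_e)\le\frac23q+c_e$ for all $e$ and all $q\in[0,2w_e/(1+2w_e)]$. With $a=\lambda w/(1+\lambda w)$, we have
\[
F(K;a)\,F\Bigl(K^*;\frac1{1+w}\Bigr)\ge\Sigma_K\bigl(a\lambda^{c-1/3},(1-a)\lambda^{c}\bigr).
\]
\end{lemma}

\begin{proof}
Represent $K$ by a connected graph with $n$ vertices, and keep each edge independently with probability $w_e/(1+w_e)$. The second factor on the left is the probability that the resulting graph is connected. Being connected is an increasing event and being a forest is a decreasing one. By Harris's inequality \cite{Harris}, such events are negatively correlated, so this factor is at least $\Sigma_K(w,1)/Z(w)$. For the random forest $I$ with weights $w$, Jensen's inequality and Lemma~\ref{lem:foster} give
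\[
\frac{Z(\lambda w)}{Z(w)}=\EE\,\lambda^{|I|}\ge\lambda^{\EE|I|}\ge\lambda^{\frac23(n-1)+\sum_ec_e}.
\]
The lemma follows, as $F(K;a)=Z(\lambda w)\prod_e(1-a_e)$ and $(1-a_e)w_e=a_e/\lambda$.
\end{proof}

We now turn to minimal counterexamples. Let $d(M)$ be the number of nontrivial parallel classes of $M$ that are not connected components, and put
\[
\Psi(M)=\rho^{d(M)}\alpha(M)^\theta\alpha^*(M)^{1-\theta},\qquad\text{where }(\theta,\rho)=(\tfrac12,1)\text{ or }(0.527,\,1.035).
\]
We need four two-terminal networks: a path $\mathsf S$ of length two, a pair $\mathsf D$ of parallel edges, the parallel connection $\mathsf{SS}$ of two copies of $\mathsf S$, and the series connection $\mathsf{DD}$ of two copies of $\mathsf D$. We attach the following numbers to them.
\[
\begin{array}{c|ccccc}
\text{type}&b_1&b_0&j&m&a\\\hline
\mathsf S&1&2&0&4&7/22\\
\mathsf D&2&1&1&2&7/11\\
\mathsf{SS}&4&4&0&14&5/11\\
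\mathsf{DD}&4&4&2&4&49/121
\end{array}
\]
Here $b_1$ counts the spanning trees of the network, $b_0$ counts its two-component spanning forests that separate the terminals, and $j$ counts its parallel pairs. Duality exchanges $\mathsf S$ with $\mathsf D$ and $\mathsf{SS}$ with $\mathsf{DD}$. A star on a parameter denotes its value at the dual type.

\begin{lemma}\label{lem:minimal}
Let $M$ be a loopless and coloopless graphic matroid with $\tau(M)>\Psi(M)$, all of whose loopless and coloopless proper minors satisfy $\tau\le\Psi$. Then $M$ has a loopless and coloopless minor $K$ whose elements can be given types so that
\begin{gather}
\tau(M)=\Sigma_K(b_1,b_0),\qquad d(M)=\sum_ej_e,\label{eq:core-trees}\\
\alpha(M)\ge F(K;a)\prod_em_e,\qquad \alpha^*(M)\ge F(K^*;a^*)\prod_em_e^*.\label{eq:core-orientations}
\end{gather}
\end{lemma}

\begin{proof}
Both $\tau$ and $\Psi$ are multiplicative over direct sums, and they agree on $U_{1,2}$. Hence $M$ is connected and has at least three elements. Put $W=\tau(M)/\Psi(M)>1$.

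We shall use the following observation. For $C_1,C_2>0$ and $0<\vartheta<1$, the function
\begin{equation}\label{eq:concave}
C_1(1-x)^\vartheta(1-y)^{1-\vartheta}+C_2x^\vartheta y^{1-\vartheta}
\end{equation}
is concave on $[0,1]^2$. Suppose that, at the point $(\xi,\frac12)$, the share of the second term in the sum lies in $[\xi,\frac12]$. The signs of the partial derivatives then show that this point maximizes \eqref{eq:concave} on the region $x\le\xi$, $y\ge\frac12$.

\emph{Step 1: every element lies in a parallel pair or a series pair.}
Suppose that $e$ lies in neither, so that $M\backslash e$ and $M/e$ are loopless and coloopless. Put $x=\alpha(M/e)/\alpha(M)$ and $y=\alpha^*(M/e)/\alpha^*(M)$. The dual of Lemma~\ref{lem:triangles}(i) gives $y\ge\frac12$. Let the ends of $e$ have $t$ common neighbours in a graph representing $M$. Then $d(M\backslash e)\le d(M)$ and $d(M/e)\le d(M)+t$, so
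\begin{equation}\label{eq:single}
W\le(1-x)^\theta(1-y)^{1-\theta}+\rho^tx^\theta y^{1-\theta}.
\end{equation}
If $\rho^t=1$, H\"older's inequality gives $W\le1$. We may thus assume that $\theta=0.527$ and $t\ge1$.

The ratio $\tau(M/e)/\tau(M\backslash e)$ is the effective resistance between the ends of $e$ after $e$ is deleted. By Rayleigh's monotonicity law \cite{LP}, it is at most $2/t$. Therefore $W\le(1+2/t)(1-x)^\theta2^{\theta-1}$. This is less than $0.961$ if $t\ge6$, and less than $0.997$ if $t\ge4$ and $x\ge\frac17$. In the remaining cases, by Lemma~\ref{lem:triangles}, we have $x\le\xi$ with $\xi$ as follows.
\[
\begin{array}{c|cccc}
t&1&2&3&4\text{ or }5\\\hline
\xi&1/3&1/4&2/9&1/7\\
\text{share of the second term, rounded}&0.42&0.38&0.36&0.32\\
\text{upper bound for the sum}&0.9999&0.991&0.993&0.972
\end{array}
\]
The last two rows refer to the right side of \eqref{eq:single} at $(\xi,\frac12)$, with $t=5$ in the last column. In each case the observation gives $W<1$, a contradiction.

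In Steps 2 and 3 we use loopless and coloopless minors $N$ obtained by removing elements from a single series or parallel class. All of them satisfy $d(N)\le d(M)$. Indeed, with at most one exception, the elements of $N$ that lie in series pairs of $M$ still lie in series pairs. By orthogonality, a nontrivial parallel class that meets a series pair is a component. Hence, by Step 1, every class counted by $d(N)$ meets a nontrivial parallel class of $M$, and different classes meet different ones. If we delete one element of a class that is a parallel pair, or remove both, the same argument gives $d(N)\le d(M)-1$.

\emph{Step 2: all nontrivial series and parallel classes have size two, no parallel pair meets a triangle, and no series pair meets a triad.}
Let $Q$ be a parallel class of size $k\ge2$, and let $e\in Q$. The minors $M\backslash e$ and $M/Q$ are loopless and coloopless, and
\begin{gather*}
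\tau(M)=\tau(M\backslash e)+\tau(M/Q),\qquad \alpha(M)=\alpha(M\backslash e),\\
\alpha^*(M)=\alpha^*(M\backslash e)+2^{k-1}\alpha^*(M/Q).
\end{gather*}
Put $x=\alpha(M/Q)/\alpha(M)$ and $y=2^{k-1}\alpha^*(M/Q)/\alpha^*(M)$. Again $y\ge\frac12$. Lemma~\ref{lem:triangles}, applied to $M\backslash(Q-e)$, gives $x\le\frac12$, and $x\le\frac13$ if $Q$ meets a triangle. With $\vartheta=\theta$, we obtain
\[
W\le(1-y)^{1-\vartheta}+x^\vartheta(2^{1-k}y)^{1-\vartheta}
\le2^{\vartheta-1}\bigl(1+x^\vartheta2^{(1-k)(1-\vartheta)}\bigr),
\]
since the middle expression decreases for $y\ge\frac12$. For a series class, the dual argument gives the same bound with $\vartheta=1-\theta$. The right side is at most the following.
\[
\begin{array}{c|ccc}
\vartheta&1/2&0.473&0.527\\\hline
k\ge3,\ x\le1/2&0.958&0.935&0.981\\
k=2,\ x\le1/3&0.996&0.981&1.012
\end{array}
\]
The entry $1.012$ concerns a parallel pair. In that case $d$ decreases in both minors, so $W\le1.012/1.035$. Every case therefore contradicts $W>1$.

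The elements of $M$ are now partitioned into series pairs and parallel pairs. Merge each pair into one element, labelled $\mathsf S$ or $\mathsf D$ accordingly. This gives a connected minor $H$ with at least two elements. By Step 2, parallel elements of $H$ are labelled $\mathsf S$, and elements in series are labelled $\mathsf D$.

\emph{Step 3: the series and parallel classes of $H$ have size at most two.}
Suppose that three series pairs $Q,Q',Q''$ of $M$ become parallel in $H$. The minor $M\backslash Q$ is loopless and coloopless. So is $M/Q$: a loop would form a triangle with $Q$, and by orthogonality it would lie in a parallel pair, contrary to Step 2. We have $T_M(x,y)=(1+x)T_{M\backslash Q}(x,y)+T_{M/Q}(x,y)$. Let $N$ be obtained from $M\backslash Q$ by merging $Q'\cup Q''$ into one element $f$. The merging rules and Lemma~\ref{lem:triangles}(i) give
\[
\alpha(M\backslash Q)=9\alpha(N\backslash f)+5\alpha(N/f)\ge14\alpha(N/f)=\tfrac72\alpha(M/Q).
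\]
Hence $x=\alpha(M/Q)/\alpha(M)\le\frac2{23}$, while $y=\alpha^*(M/Q)/\alpha^*(M)\ge\frac12$. With $\vartheta=\theta$,
\[
W\le2\Bigl(\frac{1-x}3\Bigr)^\vartheta(1-y)^{1-\vartheta}+x^\vartheta y^{1-\vartheta}.
\]
For three elements of $H$ in series, the same holds with $\vartheta=1-\theta$. At $(\frac2{23},\frac12)$, the share of the second term lies between $0.2$ and $0.22$, so the observation applies. It gives the bounds $0.989$, $0.969$, and $1.010$ for $\vartheta=\frac12$, $0.527$, and $0.473$. In the last case $Q$ is a parallel pair, so the bound may be divided by $1.035$. Again $W<1$, a contradiction.

\emph{Step 4: construction of $K$.}
In $H$, merge each parallel pair into an element of type $\mathsf{SS}$ and each series pair into an element of type $\mathsf{DD}$. The labels show that these pairs are disjoint and that $H\ne U_{1,2}$. The resulting minor $K$ is thus connected and has at least two elements. We recover $M$ by replacing each element of $K$ by its network, which gives \eqref{eq:core-trees}.

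Starting from $\alpha(M)=2^{|E|}A(M;\frac12)$, merge the pairs of $M$ and then the parallel pairs of $H$. We reach the simplification of $H$, with probabilities $\frac14$, $\frac12$, and $\frac5{14}$ on its elements of types $\mathsf S$, $\mathsf D$, and $\mathsf{SS}$. Including the powers of two, these elements contribute the factors $4$, $2$, and $14$. Apply Lemma~\ref{lem:comparison}, and then merge the series pairs of $H$ in the resulting function $F$. This is the first inequality in \eqref{eq:core-orientations}. The same argument for the cographic matroid $M^*$ gives the second.
\end{proof}

\section{Main theorems}

In the tables of this section, all computed decimals are lower bounds.

\begin{theorem}\label{thm:planar}
Every loopless and bridgeless planar graph $G$ satisfies
\[
T_G(2,0)\,T_G(0,2)\ge T_G(1,1)^2.
\]
\end{theorem}

\begin{proof}
Take $(\theta,\rho)=(\frac12,1)$. If $G$ is a counterexample, then some minor $M$ of $M(G)$ satisfies the hypotheses of Lemma~\ref{lem:minimal}. Let $K$ be the matroid given by that lemma. By planarity, both $K$ and $K^*$ are graphic.

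For each type, choose $p$ as below, and put $\mu_1=m\,\mu(a,p)$ and $\nu_1=m\,\nu(a,p)$, as defined in \eqref{eq:munu}. In each row, $p<2a/(1+a)$.
\[
\begin{array}{c|cc|cc}
\text{type}&p&h&\mu_1&\nu_1\\\hline
\mathsf S&4/15&4/73&1.652&2.615\\
\mathsf D&11/15&121/299&1.533&0.611\\
\mathsf{SS}&4/9&8/67&8.02&7.09\\
\mathsf{DD}&1/2&9/40&2.26&2.08
\end{array}
\]
By \eqref{eq:core-orientations} and Lemma~\ref{lem:trees} for $K$,
\begin{equation}\label{eq:first}
\alpha(M)\ge\Sigma_K(\mu_1,\nu_1).
\end{equation}
Applying the same lemma to $K^*$ gives $\alpha^*(M)\ge\Sigma_K(\nu_1^*,\mu_1^*)$. The four inequalities
\[
1.652\cdot0.611>1,\qquad 2.615\cdot1.533>4,\qquad 8.02\cdot2.08>16,\qquad 7.09\cdot2.26>16
\]
show that $\mu_1\nu_1^*\ge b_1^2$ and $\nu_1\mu_1^*\ge b_0^2$ for every type. By the Cauchy--Schwarz inequality and \eqref{eq:core-trees},
\[
\Psi(M)=\sqrt{\alpha(M)\alpha^*(M)}\ge\Sigma_K\bigl(\sqrt{\mu_1\nu_1^*},\sqrt{\nu_1\mu_1^*}\bigr)\ge\Sigma_K(b_1,b_0)=\tau(M).
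\]
This contradicts the choice of $M$.
\end{proof}

\begin{theorem}\label{thm:simple}
Let $G$ be a loopless and bridgeless graph in which $d$ pairs of vertices are joined by more than one edge. Then
\[
T_G(1,1)\le1.035^{\,d}\;T_G(2,0)^{0.527}\,T_G(0,2)^{0.473}.
\]
In particular, every bridgeless simple graph satisfies $\max\{T_G(2,0),T_G(0,2)\}\ge T_G(1,1)$.
\end{theorem}

\begin{proof}
Take $(\theta,\rho)=(0.527,\,1.035)$. Since $d(M(G))\le d$, a counterexample again yields matroids $M$ and $K$ as in Lemma~\ref{lem:minimal}. Inequality \eqref{eq:first} still holds, because its proof uses only that $K$ is graphic. We combine it with two further bounds, whose parameters are listed here.
\[
\begin{array}{c|ccc|cc|c|cc}
\text{type}&w&q_0&c&\mu_2&\nu_2&\tilde p&\mu_3&\nu_3\\\hline
\mathsf S&4/7&0.325&0.059&2.690&5.389&0.297&0.3522&0.7204\\
\mathsf D&15/7&0.7135&0.163&5.269&2.814&0.702&0.7285&0.3506\\
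\mathsf{SS},\mathsf{DD}&50/49&0.5&0.1&26.68&29.93&0.52&0.567&0.521
\end{array}
\]

In each row, the tangent line to $\Pi(\cdot,w)$ at $q_0$ lies below $\frac23q+c$ at $q=0$ and at $q=1$. By concavity, the hypothesis of Lemma~\ref{lem:harris} holds. Take $\lambda=49/60$ and put $\hat a=\lambda w/(1+\lambda w)$. In the three rows, $\hat a$ equals $\frac7{22},\frac7{11},\frac5{11}$, and $1/(1+w)$ equals $\frac7{11},\frac7{22},\frac{49}{99}$. Thus $\hat a\ge a$ and $1/(1+w)\ge a^*$ for every type. By \eqref{eq:core-orientations}, the monotonicity of $F$, and Lemma~\ref{lem:harris},
\begin{equation}\label{eq:second}
\alpha(M)\alpha^*(M)\ge\Sigma_K(\mu_2,\nu_2),\qquad
\mu_2=mm^*\hat a\lambda^{c-1/3},\quad \nu_2=mm^*(1-\hat a)\lambda^{c}.
\end{equation}

Next, apply Lemma~\ref{lem:trees} with $\tilde p$ and $\tilde a=\tilde p/(2-\tilde p)$, for which $h=\tilde a$. Since $F$ is a probability,
\begin{equation}\label{eq:third}
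1\ge\Sigma_K(\mu_3,\nu_3),\qquad \mu_3=\tilde a\exp(1-\tilde p),\quad \nu_3=(1-\tilde a^2)\exp(-\tilde p).
\end{equation}

Raise \eqref{eq:first}, \eqref{eq:second}, and \eqref{eq:third} to the powers $0.054$, $0.473$, and $0.473$, which add up to $1$. H\"older's inequality and the formula for $d(M)$ in \eqref{eq:core-trees} give $\Psi(M)\ge\Sigma_K(\mu_4,\nu_4)$, where
\[
\mu_4=1.035^{\,j}\mu_1^{0.054}(\mu_2\mu_3)^{0.473},\qquad
\nu_4=1.035^{\,j}\nu_1^{0.054}(\nu_2\nu_3)^{0.473}.
\]
The tabulated values yield the following.
\[
\begin{array}{c|cccc}
&\mathsf S&\mathsf D&\mathsf{SS}&\mathsf{DD}\\\hline
\mu_4&1.001&2.0008&4.04&4.04\\
\nu_4&2.0005&1.001&4.07&4.08
\end{array}
\]
Thus $\mu_4\ge b_1$ and $\nu_4\ge b_0$ for every type, and $\Psi(M)\ge\tau(M)$, a contradiction. For a simple graph we have $d=0$, and a weighted geometric mean of two numbers is at most their maximum.
\end{proof}

\end{document}
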